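\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\title{\bf The Minimum Number of Prime Factors of Sums of Three or More Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}
Erd\H{o}s and Tur\'an asked how few primes can divide the pairwise sums of $n$ positive integers. We find the order of magnitude for three or more summands. If $A_1,A_2,A_3$ are arbitrary sets of $n$ integers, then at least $cn/\log n$ primes divide nonzero elements of $A_1+A_2+A_3$, which is best possible. For positive integers we describe the sets that attain this order. We also show that, for $n^{1-\eta}\le y\le n$, the largest possible proportion of $y$-smooth sums is $1-\log(\log n/\log y)+O(1/\log n)$. It follows that the sets with the most $k$-subset divisors, in the sense of Huynh and Zbarsky, must have totals with many prime factors, and we determine how many up to a constant factor.

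\section{Introduction}
If $X$ is a finite set of integers, let $\omega(X)$ be the number of primes that divide at least one nonzero element of $X$. For a positive integer $N$, write $\omega(N)=\omega(\{N\})$. If $S$ is a set of primes, an \emph{$S$-unit} is a positive integer whose prime factors all lie in $S$. When $S$ consists of the primes up to $y$, the $S$-units are called \emph{$y$-smooth}. Implied constants are absolute unless a subscript shows otherwise.

Let $A=\{a_1<\cdots<a_n\}$ be a set of positive integers with total $\sum A$, and let $\Sigma_k(A)$ be the set of sums of its $k$-subsets. A subset is a \emph{divisor} of $A$ if its sum divides $\sum A$, and $d_k(A)$ counts the divisors of size $k$. The set $A$ is a \emph{$k$-anti-pencil} if these are exactly the $k$-subsets that avoid $a_n$. Settling a corrected form of a conjecture of Huynh~\cite{Huynh}, Zbarsky~\cite{Zbarsky} proved that, outside finitely many pairs $(k,n)$ with $1<k<n$, every $A$ with $d_k(A)\ge\binom{n-1}{k}$ is a $k$-anti-pencil.

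An anti-pencil is built by choosing $a_n$ so that $\sum A$ is a multiple of every $k$-subset sum of the other elements. How many prime factors does such a total need? For $k=2$ this is the problem of Erd\H{o}s and Tur\'an~\cite{ET}. They proved in 1934 that $\omega(\Sigma_2(A))\gg\log n$, while the set $\{1,\ldots,n\}$ gives $O(n/\log n)$. Gy\H{o}ry, Stewart and Tijdeman~\cite{GST1,GST3} obtained logarithmic bounds for sums taken from two or more different sets. An argument announced in 2026 raises the Erd\H{o}s--Tur\'an bound to order $\sqrt n$ (see~\cite{Bloom}; we do not rely on it). We know of no larger exponent for any fixed number of summands. Much more is known for dense subsets of an interval, for which see S\'ark\"ozy and Stewart~\cite{SS} and Croot~\cite{Croot}. The difficulty in general is that the elements may be arbitrarily large in terms of $n$.

We show that the correct order can be reached as soon as there are three summands.

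\begin{theorem}\label{three}
If $A_1,A_2,A_3$ are finite sets of integers, each with at least $n\ge2$ elements, then
\[
\omega(A_1+A_2+A_3)\gg\frac{n}{\log n}.
\]
In particular, some nonzero sum has a prime factor $\gg n$.
\end{theorem}

Both bounds are sharp for $A_i=\{1,\ldots,n\}$. The case of more summands follows by fixing all but three of them.

Theorem~\ref{three} comes from a stronger statement, which bounds the proportion of sums composed of given primes and has the correct main term.

\begin{theorem}\label{main}
There are absolute constants $\eta,C>0$ with the following property. Let $n\ge 2$ be real. Let $X_1,X_2,X_3$ be independent random variables, each supported on finitely many positive integers and taking no value with probability greater than $1/n$. If $y\ge n^{1-\eta}$ and $S$ is a set of at most $\pi(y)$ primes, then
\[
\P(X_1+X_2+X_3\text{ is an $S$-unit})\le 1-\log\frac{\log n}{\log y}+\frac{C}{\log n}.
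\]
\end{theorem}

Suppose that $y\le n$, the $X_i$ are uniform on $\{1,\ldots,n\}$, and $S$ is the set of primes up to $y$. Then the sum fails to be an $S$-unit with probability at most
\[
\sum_{y<p\le3n}\Big(\frac1p+\frac1n\Big)=\log\frac{\log n}{\log y}+O\Big(\frac1{\log n}\Big).
\]
So Theorem~\ref{main} is sharp up to the value of $C$. The proof also shows that, after a common factor is removed, only dense sets can attain the order in Theorem~\ref{three}.

\begin{theorem}\label{inverse}
Fix $K>0$ and let $n$ be sufficiently large in terms of $K$. If $A_1,A_2,A_3$ are sets of $n$ positive integers with $\omega(A_1+A_2+A_3)\le Kn/\log n$, then
\[
\max(A_1+A_2+A_3)\ll_K n\cdot\gcd(A_1+A_2+A_3).
\]
\end{theorem}

We now return to subsets of a given size.

\begin{theorem}\label{ksums}
Uniformly for $3\le k\le n-3$, the minimum of $\omega(\Sigma_k(A))$ over all sets $A$ of $n$ positive integers has order
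\[
F(k,n)=\frac{k(n-k)}{\log n}\,\log\frac{2n}{n-k}.
\]
\end{theorem}

The case $k=\lfloor n/2\rfloor$ gives as a by-product the lower bound $\gg n^2/\log n$ that Erd\H{o}s, S\'ark\"ozy and Stewart~\cite{ESS} conjectured for the set of all subset sums. For subset divisors we obtain the following two statements.

\begin{corollary}\label{pencil}
Uniformly for $3\le k\le n-4$, the minimum of $\omega(\sum A)$ over all sets $A$ of $n$ positive integers with $d_k(A)\ge\binom{n-1}{k}$ has order $F(k,n)$.
\end{corollary}

\begin{corollary}\label{restricted}
Fix $k\ge3$ and let $n^{1-\eta}\le y\le n$. The maximum of $d_k(A)$ over all sets $A$ of $n$ positive integers with $\omega(\sum A)\le\pi(y)$ is
\[
\left(1-\log\frac{\log n}{\log y}+O_k\Big(\frac1{\log n}\Big)\right)\binom nk.
\]
\end{corollary}

Our starting point is that if a prime power often divides a sum, then it often divides differences of the summands. Counting the prime powers in differences is the idea of Gallagher's larger sieve~\cite{Gallagher}, which has been applied to ternary sumsets of bounded size, for example by Elsholtz and Harper~\cite{EH}. Comparing sums with differences through positive definiteness is also an idea that we recall from the $\sqrt n$ argument. The new step is that with three summands this comparison loses a constant factor, unless the residues are spread over a subgroup (Lemma~\ref{local}). The groups $\Z/p^j\Z$ have few subgroups, and this forces the sums to be of size roughly $n$ after rescaling (Lemma~\ref{small}).

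\section{Lemmas}

Throughout, $p$ is a prime and $q$ is a prime power. Let $\Lambda(p^j)=\log p$ for $j\ge1$, so that $\log w=\sum_{q\mid w}\Lambda(q)$. We use the estimates of Chebyshev and Mertens: for $x\ge2$ and a constant $B$,
\[
\pi(x)\asymp\frac{x}{\log x},\quad \sum_{p\le x}\frac{\log p}{p-1}=\log x+O(1),\quad \sum_{p\le x}\frac1p=\log\log x+B+O\Big(\frac1{\log x}\Big).
\]

For real $n\ge2$, call $(X_1,X_2,X_3)$ an \emph{$n$-triple} if the $X_i$ are independent, each is supported on finitely many nonnegative integers, none takes any value with probability greater than $1/n$, and $W=X_1+X_2+X_3$ is always positive. By a \emph{value} of a random variable we mean one taken with positive probability. The triple is \emph{reduced} if the values of $W$ have greatest common divisor $1$.

\begin{remark}\label{reduce}
Let $g$ be the greatest common divisor of the values of $W$, and let $\mu_i$ be the least value of $X_i$. Any two values of $X_i$ are congruent modulo $g$. Hence
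\[
\left(\frac{X_1+\mu_2+\mu_3}{g},\ \frac{X_2-\mu_2}{g},\ \frac{X_3-\mu_3}{g}\right)
\]
is a reduced $n$-triple with sum $W/g$. If some value of $W$ is an $S$-unit, then so is $g$, and $W/g$ is an $S$-unit exactly when $W$ is.
\end{remark}

Fix an $n$-triple, and let $X_i'$ be an independent copy of $X_i$. For $\{i,j,l\}=\{1,2,3\}$ and a value $x$ of $X_i$, define
\begin{align*}
\kappa_i(q)&=\P(X_i\equiv X_i'\bmod q),& h(q)&=\P(q\mid W),\\
\bar\kappa_i(q)&=\tfrac12\big(\kappa_j(q)+\kappa_l(q)\big),& h_{i,x}(q)&=\P(q\text{ divides }W\mid X_i=x).
\end{align*}
Let $\kappa=\frac13(\kappa_1+\kappa_2+\kappa_3)$ and $\Delta=\kappa-h$, and put $h(1)=1$. The Cauchy--Schwarz inequality gives $h_{i,x}\le\sqrt{\kappa_j\kappa_l}$. Therefore
\begin{equation}\label{cs}
h_{i,x}\le\bar\kappa_i,\qquad h\le\bar\kappa_i,\qquad \Delta\ge0,
\end{equation}
where the last two inequalities follow by averaging over $x$ and then over $i$.

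\begin{lemma}\label{global}
Let $Q$ be a finite set of prime powers. Put $\ell=\sum_{q\in Q}\Lambda(q)$ and $R(w)=\sum_{q\mid w,\,q\notin Q}\Lambda(q)$. For every $i$ and every value $x$ of $X_i$,
\begin{equation}\label{cond}
\sum_{q\in Q}\Lambda(q)\big(\bar\kappa_i(q)-h_{i,x}(q)\big)\le\frac\ell n+\E[R(W)\mid X_i=x].
\end{equation}
Consequently,
\begin{equation}\label{uncond}
\sum_{q\in Q}\Lambda(q)\Delta(q)\le\frac\ell n+\E R(W).
\end{equation}
\end{lemma}

\begin{proof}
If $X_j\ne X_j'$, then the sum of $\Lambda(q)$ over the $q\in Q$ dividing $X_j-X_j'$ is at most $\log|X_j-X_j'|\le\log\max(X_j,X_j',1)$. The event $X_j=X_j'$ has probability at most $1/n$, and on it the same sum equals $\ell$. Writing $G_j(t)=\P(X_j\le t)$, we get
\[
\sum_{q\in Q}\Lambda(q)\kappa_j(q)\le\frac\ell n+\E\log\max(X_j,X_j',1)=\frac\ell n+\int_1^\infty\big(1-G_j(t)^2\big)\frac{dt}t.
\]
Average this with the same inequality for $X_l$, and use $G_jG_l\le\frac12(G_j^2+G_l^2)$. This gives
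\[
\sum_{q\in Q}\Lambda(q)\bar\kappa_i(q)\le\frac\ell n+\E\log\max(X_j,X_l,1)\le\frac\ell n+\E[\log W\mid X_i=x].
\]
The last expectation equals $\sum_{q\in Q}\Lambda(q)h_{i,x}(q)+\E[R(W)\mid X_i=x]$, which proves \eqref{cond}. Averaging over $x$ and $i$ gives \eqref{uncond}.
\end{proof}

Call $q$ \emph{heavy} if $h(q)\ge3/4$ and \emph{light} otherwise.

\begin{lemma}\label{local}
Let $q$ be a power of $p$.
\begin{enumerate}
\item[(a)] If $q$ is heavy, then $1-h(q)\le6\Delta(q)$.
\item[(b)] If $q$ is light, then $h(q)\le\frac1p\,h(q/p)+300\Delta(q)$.
\item[(c)] We always have $\frac1p-h(p)\le\frac12\Delta(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in\Z/q\Z$, let $\phi_i(\xi)=\E\exp(2\pi\sqrt{-1}\,\xi X_i/q)$ and
\[
t(\xi)=\operatorname{Re}\big(\phi_1(\xi)\phi_2(\xi)\phi_3(\xi)\big)=\E\cos(2\pi\xi W/q).
\]
Fourier inversion, Parseval's identity and the AM--GM inequality give
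\begin{equation}\label{fourier}
h(q)=\frac1q\sum_\xi t(\xi),\qquad
\kappa(q)=\frac1q\sum_\xi\frac{|\phi_1|^2+|\phi_2|^2+|\phi_3|^2}{3}\ge\frac1q\sum_\xi|t(\xi)|^{2/3}.
\end{equation}
Put $D=|t|^{2/3}-t$. Then $D\ge0$ and $\sum_\xi D(\xi)\le q\Delta(q)$. Also
\begin{equation}\label{gain}
D=t^{2/3}(1-t^{1/3})\ge\tfrac13\,t(1-t)\qquad\text{whenever }t\ge0.
\end{equation}

(a) For every $\xi$ we have $t(\xi)\ge h(q)-(1-h(q))\ge\frac12$, so $D\ge\frac16(1-t)$ by \eqref{gain}. Now average over $\xi$.

(b) The multiples of $p$ contribute exactly $\frac1p\,h(q/p)$ to the formula for $h(q)$ in \eqref{fourier}. So it is enough to prove
\begin{equation}\label{units}
\sum_{p\nmid\xi}t(\xi)\le288\sum_\xi D(\xi).
\end{equation}
Let $\Gamma=\{\xi: t(\xi)\ge31/32\}$. This set contains $0$, and $\Gamma=-\Gamma$. Outside $\Gamma$ we have $t\le96D$, by \eqref{gain} if $t\ge 0$ and trivially otherwise. Thus \eqref{units} holds if $\Gamma$ consists of multiples of $p$.

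Suppose instead that $\Gamma$ contains a generator $\xi_0$ of $\Z/q\Z$. We will show that $|\Gamma|\le192\sum_\xi D(\xi)$, which gives \eqref{units} because $t\le1$. The function
\[
\sqrt{1-t(\xi)}=\Big(\tfrac12\,\E\big|1-\exp(2\pi\sqrt{-1}\,\xi W/q)\big|^2\Big)^{1/2}
\]
is subadditive in $\xi$, by the triangle inequality in $L^2$. Writing $m\Gamma$ for the $m$-fold sumset, it follows that $t\ge7/8$ on $2\Gamma$ and $t\ge1/2$ on $4\Gamma$.

The average of $t$ is $h(q)<3/4$, so $2\Gamma$ is not the whole group. Since $0\in2\Gamma$ and $\xi_0$ is a generator, there is a $\zeta\in2\Gamma$ such that $z=\zeta+\xi_0\notin2\Gamma$. The translate $z+\Gamma$ lies in $4\Gamma$. It is disjoint from $\Gamma$, because $z\notin\Gamma-\Gamma$. Hence $1/2\le t<31/32$ on $z+\Gamma$, and \eqref{gain} gives $D\ge1/192$ at each of these $|\Gamma|$ points, as required.

(c) Take $q=p$ in \eqref{fourier}. Each term $|t|^{2/3}+t$ is nonnegative, and the term with $\xi=0$ equals $2$. So $\kappa(p)+h(p)\ge2/p$, which is (c).
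\end{proof}

The next lemma bounds all values of $W$, not only the typical ones.

\begin{lemma}\label{small}
There is an absolute constant $C_0\ge1$ with the following property. Let $(X_1,X_2,X_3)$ be a reduced $n$-triple and $S$ a finite set of primes. Suppose that
\[
\varepsilon:=\frac{|S|}{n}+\max_{i,x}\P(W\text{ is not an $S$-unit}\mid X_i=x)\le10^{-3}.
\]
Then there is an $S$-unit $T$ such that, if each value $w$ of $W$ is written as $w=Tu(w)/v(w)$ with $u(w),v(w)$ coprime positive integers, then
\[
U:=\max_w u(w)\le C_0n^{1+C_0\varepsilon},\qquad V:=\max_w v(w)\le n^{C_0\varepsilon}.
\]
Moreover, $T\le V!$, every prime power dividing a value of $W$ is at most $UV$, and the largest divisor of a value of $W$ with no prime factor in $S$ is at most $U$.
\end{lemma}

\begin{proof}
Since $h(p^j)$ is nonincreasing in $j$, there is a positive integer $T$ whose prime power divisors are exactly the heavy ones. For $p\notin S$ we have $h(p)\le\varepsilon$, so $T$ is an $S$-unit. By construction,
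\begin{equation}\label{uv}
\log u(w)=\sum_{q\text{ light},\ q\mid w}\Lambda(q),\qquad \log v(w)=\sum_{q\text{ heavy},\ q\nmid w}\Lambda(q).
\end{equation}
For each prime $p$, some value $w_0$ is not divisible by $p$. The power of $p$ in $T$ then divides $v(w_0)$, so it is at most $V$. As every value $w$ divides $Tu(w)$, the three claims in the last sentence of the lemma follow.

Let $M=\log(UV)$, and let $Q$ be the set of powers of primes in $S$ that divide some value of $W$. Note that $Q$ contains every heavy prime power. In the notation of Lemma~\ref{global}, we have $\ell\le|S|M$ and $R(w)\le M$, and $R(w)=0$ when $w$ is an $S$-unit. Thus the right sides of \eqref{cond} and \eqref{uncond} are at most $\varepsilon M$. Averaging \eqref{cond} over $x$ also gives $\sum_{q\in Q}\Lambda(q)(\bar\kappa_i(q)-h(q))\le\varepsilon M$. By \eqref{cs}, we have $h_{i,x}-h\le\bar\kappa_i-h$ and $h-h_{i,x}\le\bar\kappa_i-h_{i,x}$, with nonnegative right sides. Hence
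\begin{equation}\label{close}
\Big|\sum_{q\in Q'}\Lambda(q)\big(h_{i,x}(q)-h(q)\big)\Big|\le\varepsilon M\qquad\text{for all }Q'\subseteq Q\text{ and all }i,x.
\end{equation}

We first bound the denominators. Lemma~\ref{local}(a) and \eqref{uncond} give
\[
\E\log v(W)=\sum_{q\text{ heavy}}\Lambda(q)(1-h(q))\le6\varepsilon M.
\]
By \eqref{close}, it follows that
\begin{equation}\label{den}
\E[\log v(W)\mid X_i=x]\le7\varepsilon M\qquad\text{for all }i,x.
\end{equation}

Next we bound the numerators. For $p\in S$, the light powers of $p$ in $Q$ have consecutive exponents. Let $H_p$ and $\Delta_p$ be the sums of $h(q)$ and $\Delta(q)$ over these powers. Summing Lemma~\ref{local}(b) gives $H_p\le(1+H_p)/p+300\Delta_p$, so
\[
H_p\le\frac1{p-1}+600\Delta_p.
\]
Put $\sigma=\sum_{p\in S}\frac{\log p}{p-1}$. Then \eqref{uncond} shows that the sum of $\Lambda(q)h(q)$ over the light $q\in Q$ is at most $\sigma+600\varepsilon M$. Replacing $h$ by $h_{i,x}$ adds at most $\varepsilon M$, by \eqref{close}. The prime powers outside $Q$ add $\E[R(W)\mid X_i=x]\le\varepsilon M$. So by \eqref{uv},
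\begin{equation}\label{num}
\E[\log u(W)\mid X_i=x]\le\sigma+602\varepsilon M\qquad\text{for all }i,x.
\end{equation}

Now fix any value $w=x_1+x_2+x_3$, where $x_i$ is a value of $X_i$. Let $W_i$ be the random variable obtained from $W$ by replacing $X_i$ with $x_i$. It has the law of $W$ given $X_i=x_i$. At every point of the probability space,
\[
w=W_1+W_2+W_3-2W.
\]
Dividing by $T$, we see that $v(w)$ divides $v(W_1)v(W_2)v(W_3)v(W)$. Taking logarithms and expectations, and using \eqref{den}, we obtain
\[
\log v(w)\le27\varepsilon M.
\]
If $x_i$ is the largest of the three summands, then $w\le3x_i\le3W_i\le3Tu(W_i)$. So \eqref{num} gives $\log(w/T)\le\log3+\sigma+602\varepsilon M$. Since $u(w)=(w/T)v(w)$ and $w$ was arbitrary,
\begin{equation}\label{UV}
\log V\le27\varepsilon M,\qquad\log U\le\log3+\sigma+629\varepsilon M.
\end{equation}

Finally, $(\log x)/(x-1)$ is decreasing, so
\[
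\sigma\le\sum_{p\le n}\frac{\log p}{p-1}+|S|\frac{\log n}{n-1}\le\log n+2\varepsilon\log n+O(1).
\]
Adding the inequalities in \eqref{UV} gives $M\le\log3+\sigma+656\varepsilon M$. As $\varepsilon\le10^{-3}$, we get $M\ll\log n$. Substituting this back into \eqref{UV} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Choose an absolute constant $\delta_0>0$ with $3\delta_0\le10^{-3}$ and $3C_0\delta_0\le0.05$. Choose $\eta\in(0,0.1]$ with $-\log(1-\eta)\le\delta_0$. We may assume that $n$ is large and that $y\le n$, since otherwise the bound is trivial for a suitable $C$. Add all primes up to $y$ to $S$. This can only increase the probability that we are bounding, and now $|S|\le2\pi(y)$.

Call $W$ \emph{bad} if it is not an $S$-unit, and let $\delta$ be the probability of this. We must show that
\begin{equation}\label{goal}
\delta\ge\log\frac{\log n}{\log y}-O\Big(\frac1{\log n}\Big).
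\end{equation}
If $\delta\ge\delta_0$, this follows from the choice of $\eta$. So assume that $\delta<\delta_0$.

\subsection{Removing exceptional summands}
Among all events of the form $E=\{X_1\in B_1,\ X_2\in B_2,\ X_3\in B_3\}$, choose one that minimizes
\[
\P(E\text{ and }W\text{ is bad})-2\delta_0\P(E).
\]
The minimum is at most $\delta-2\delta_0<0$, so $\P(E)>0$. With $\delta^*=\P(W\text{ is bad}\mid E)$, we have
\[
\P(E)(2\delta_0-\delta^*)\ge2\delta_0-\delta>\delta_0.
\]
Hence $\P(E)>1/2$ and $\delta^*\le\delta$. Deleting one value $x$ from $B_i$ cannot lower the minimum, so
\[
\P(W\text{ is bad}\mid E,\ X_i=x)\le2\delta_0
\]
for every value $x\in B_i$.

From now on we condition on $E$. The $X_i$ remain independent and form an $(n/2)$-triple. By Remark~\ref{reduce}, we may take it to be reduced. Lemma~\ref{small} applies with $n/2$ in place of $n$ and with
\[
\varepsilon\le2\delta_0+4\pi(n)/n\le3\delta_0.
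\]
For large $n$ it gives $U\le n^{1.1}$ and $V\le n^{0.1}$.

\subsection{Counting the bad sums}
Every prime outside $S$ exceeds $y$, and $U<y^2$. So each bad value of $W$ is an $S$-unit times a single prime outside $S$, and that prime is at most $n^{1.1}$. Let $P$ be the set of primes up to $n$ that are not in $S$, and let $\delta'$ be the probability that $W$ has a prime factor outside $S\cup P$. Then
\begin{equation}\label{split}
\delta^*=\delta'+\sum_{p\in P}h(p).
\end{equation}

Apply Lemma~\ref{global} to the set $Q$ consisting of $P$ together with the powers of primes in $S$ that divide some value of $W$. We have
\[
\ell\le\pi(n)\log n+|S|\log(UV)\ll n,\qquad \E R(W)\le1.1\,\delta'\log n.
\]
Since $\Delta\ge0$, inequality \eqref{uncond} gives
\[
\sum_{p\in P}\Delta(p)\log p\le1.1\,\delta'\log n+O(1).
\]
Each $p\in P$ has $\log p\ge0.9\log n$. By Lemma~\ref{local}(c),
\[
\sum_{p\in P}\Big(\frac1p-h(p)\Big)\le\frac12\sum_{p\in P}\Delta(p)\le\frac{1.1}{1.8}\,\delta'+O\Big(\frac1{\log n}\Big).
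\]
Combining this with \eqref{split}, we find
\[
\delta\ge\delta^*\ge\sum_{p\in P}\frac1p-O\Big(\frac1{\log n}\Big)\ge\sum_{y<p\le n}\frac1p-\frac{|S|}{y}-O\Big(\frac1{\log n}\Big).
\]
Now $|S|/y\ll1/\log n$, so Mertens' estimate gives \eqref{goal}. \qed

\section{Proofs of the Remaining Results}

\subsection{Theorem~\ref{three}}
The sumset has at least four elements, so $\omega(A_1+A_2+A_3)\ge1$. We may therefore assume that $n$ is large.

Suppose first that the sets consist of positive integers. Let $S$ be the set of primes dividing the sums, let $r=|S|$, and let $p_r$ be the $r$th prime. Apply Theorem~\ref{main} with $X_i$ uniform on $A_i$ and $y=\max(p_r,n^{1-\eta})$. The probability is $1$, so
\[
\log y\ge e^{-C/\log n}\log n\ge\log n-C.
\]
For large $n$ this forces $y=p_r\gg n$. Hence $r=\pi(p_r)\gg n/\log n$, and the largest prime in $S$ is at least $p_r\gg n$.

In general, let $m_i$ be a median element of $A_i$. Negating all three sets if necessary, assume that $m=m_1+m_2+m_3\ge0$. Keep only the elements of $A_i$ above $m_i$, of which there are at least $\lfloor(n-1)/2\rfloor$. Translate the three resulting sets by $m-m_1$, $-m_2$ and $-m_3$ respectively. This makes them positive without changing their sums, so the first case applies. \qed

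\subsection{Theorem~\ref{inverse}}
Let $X_i$ be uniform on $A_i$, and reduce the triple as in Remark~\ref{reduce}. Let $S$ be the set of primes dividing the sums. Lemma~\ref{small} applies with $\varepsilon\le K/\log n$, and gives $V\le e^{C_0K}$ and $U\le C_0e^{C_0K}n$. Every reduced sum is at most $TU\le V!\,U\ll_K n$. \qed

\subsection{Theorem~\ref{ksums}}
Put $m=n-k$ and $L=km$, so that $n\le L\le n^2$.

For the upper bound, take $A=\{1,\ldots,n\}$. Then $\Sigma_k(A)$ consists of $L+1$ consecutive integers, and the largest is some $N\le kn$. There are $O(L/\log n)$ primes up to $L+1$. Every larger prime that divides one of the sums also divides
\[
\binom{N}{L+1}\le\Big(\frac{en}{m}\Big)^{L+1},
\]
so there are at most $(L+1)\log(en/m)/\log n$ such primes. The total is $O(F(k,n))$.

For the lower bound, write $k=k_1+k_2+k_3$ and $m=m_1+m_2+m_3$ with $k_i\ge\lfloor k/3\rfloor\ge k/5$ and $m_i\ge\lfloor m/3\rfloor\ge m/5$. Partition $A$ into parts $A_i$ of size $k_i+m_i$, and let $B_i=\Sigma_{k_i}(A_i)$. Then $B_1+B_2+B_3\subseteq\Sigma_k(A)$. We can pass from the $k_i$ smallest elements of $A_i$ to the $k_i$ largest in $k_im_i$ steps, each of which replaces one element by the next larger one. The sum rises at every step, so
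\[
|B_i|\ge k_im_i+1\ge\max(2,L/25).
\]
Theorem~\ref{three} now gives $\omega(\Sigma_k(A))\gg L/\log n$. This is enough when $n/m$ is bounded.

Suppose then that $n/m$ exceeds a large absolute constant. In particular, $k\ge3n/4$ and $L/25\ge 2$. Let $t=\lfloor n/2\rfloor$. Every $k$-subset has at least $n/4$ elements larger than $a_t$, so its sum is at least $na_t/4$. There is a $j<t$ with $a_{j+1}-a_j\le a_t/(t-1)$. Choose the partition so that $a_j,a_{j+1}\in A_1$. Exchanging these two elements produces sums $w>w'$ in $B_1+B_2+B_3$ with
\begin{equation}\label{ratio}
\frac{w}{w'}\le1+\frac4{n(t-1)}.
\end{equation}

Let $S$ be the set of primes dividing elements of $\Sigma_k(A)$, and let $\varepsilon=25|S|/L$. If $\varepsilon>10^{-3}$, then $|S|\gg L\ge F(k,n)$. Otherwise, take $X_i$ uniform on $B_i$, reduce this $(L/25)$-triple, and apply Lemma~\ref{small}. Reduction does not change ratios of sums, so $w/w'$ is a fraction with denominator at most $UV$. Thus $w/w'\ge1+1/(UV)$, and \eqref{ratio} gives
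\[
n^2\ll UV\ll L^{1+2C_0\varepsilon}\le nm\cdot n^{4C_0\varepsilon}.
\]
Since $n/m$ is large, it follows that $\varepsilon\gg\log(2n/m)/\log n$. That is, $|S|\gg F(k,n)$. \qed

\subsection{Corollary~\ref{pencil}}
In the given range, $F(k,n-1)\asymp F(k,n)$. Suppose that $d_k(A)\ge\binom{n-1}{k}$. For the finitely many exceptional pairs in Zbarsky's theorem, the bound $\omega(\sum A)\ge1$ is enough. For all other pairs, $A$ is a $k$-anti-pencil, so every element of $\Sigma_k(A\setminus\{a_n\})$ divides $\sum A$. Theorem~\ref{ksums} gives $\omega(\sum A)\gg F(k,n)$.

Conversely, take $A=\{1,\ldots,n-1,a_n\}$, choosing $a_n$ so that $\sum A$ is a large power of the product of the elements of $\Sigma_k(\{1,\ldots,n-1\})$. Then $d_k(A)\ge\binom{n-1}{k}$, and the upper bound in the previous subsection gives $\omega(\sum A)\ll F(k,n)$. \qed

\subsection{Corollary~\ref{restricted}}
We may assume that $n$ is large in terms of $k$. Suppose that $\omega(\sum A)\le\pi(y)$, and let $S$ be the set of prime factors of $\sum A$. Write $k=k_1+k_2+k_3$ with each $k_i\ge1$. Partition $A$ uniformly at random into parts $A_1,A_2,A_3$ of fixed, nearly equal sizes, and choose a uniform $k_i$-subset of each $A_i$ independently. By symmetry, the union is a uniform $k$-subset of $A$.

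Given the partition, the sums $X_i$ of the three subsets are independent. Revealing all but one element of the $i$th subset shows that $X_i$ takes no value with probability greater than $1/(|A_i|-k_i+1)\le4/n$. The sum of a divisor is an $S$-unit, so Theorem~\ref{main}, with $n/4$ in place of $n$, gives the upper bound.

For the lower bound, take $A=\{1,\ldots,n-1,a_n\}$ with $\sum A$ a large power of $\prod_{p\le y}p$. Every $k$-subset of $\{1,\ldots,n-1\}$ with a $y$-smooth sum is then a divisor. Revealing all but one element again, a prime $p$ divides the sum of a random such $k$-subset with probability at most $(n/p+1)/(n-k)$. So the proportion of these subsets that are not divisors is at most
\[
\frac{n}{n-k}\sum_{y<p\le kn}\Big(\frac1p+\frac1n\Big)=\log\frac{\log n}{\log y}+O_k\Big(\frac1{\log n}\Big).
\]
Since $\binom{n-1}{k}=(1-k/n)\binom nk$, the result follows. \qed

\section{Conclusion}
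Our results say nothing new about two summands, so they leave the original Erd\H{o}s--Tur\'an problem open. The third summand is needed in Lemma~\ref{local}, where it supplies the exponent $2/3$. With two summands the function $D$ would be $|t|-t$. This vanishes for $t\ge0$, so there would be nothing to bound the size of the sums.

We have not tried to optimize the constants. Theorem~\ref{inverse} reduces the following question, for positive integers, to sets of positive density in an interval.

\begin{problem}
If $A_1,A_2,A_3$ are sets of $n$ positive integers, is $\omega(A_1+A_2+A_3)\ge(3-o(1))n/\log n$?
\end{problem}

For $1\le u\le2$, the expression $1-\log u$ is Dickman's function $\rho(u)$, the limiting proportion of integers up to $n$ that are $n^{1/u}$-smooth. Theorem~\ref{main} shows that no ternary sumset does better than an interval when $u$ is close to $1$. Our proof needs $\eta$ to be small, and it would be interesting to remove this restriction.

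\begin{problem}
Fix $u>1$. If $A_1,A_2,A_3$ are sets of $n$ positive integers, is the proportion of triples in $A_1\times A_2\times A_3$ with an $n^{1/u}$-smooth sum at most $\rho(u)+o(1)$?
\end{problem}

\end{document}
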